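\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\hd}{\dim_{\mathcal H}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\title[Angles and distances below the Falconer exponent]
{On angles and distances determined by fractal sets below the Falconer exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $d/3$ is, up to an additive constant, the critical dimension for a
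subset of $\R^d$ to determine a set of angles of positive dimension. If a compact
set has Hausdorff dimension greater than $d/3+4$, then its angles form a set of
dimension greater than $1/2$. For every $s<\lfloor d/3\rfloor-2$, there is a compact
set of dimension at least $s$ whose angles form a set of dimension zero. We also
prove that if $E$ carries an $s$-dimensional measure with power decay near
hyperplanes, then its distance set has dimension at least $\min\{1,2s/(d+1)\}$.
Lattice examples show that one cannot do better than $2s/d$. The proofs combine the
Furstenberg set estimate of Ren and Wang with an induction on subspaces and a
weighted form of Mann's $\alpha+\beta$ theorem.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the angles spanned by a fractal whose dimension is well below
half that of the ambient space.

\begin{definition}
For distinct $x,y,z\in\R^d$, let $\theta(x,y,z)$ be the angle between $y-x$ and
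$z-x$. For $E\subset\R^d$, put
\[
\mathcal A(E)=\{\theta(x,y,z):x,y,z\in E\text{ distinct}\},\qquad
\Delta(E)=\{|x-y|:x,y\in E\}.
\]
\end{definition}

Which dimension forces $\mathcal A(E)$ to be large? Iosevich, Mourgoglou and Palsson
\cite{IMP} obtained positive Lebesgue measure for $\hd E>\frac{d+1}2$, and Iosevich and
Palsson \cite{IP} lowered the exponent to $\frac d2$. In the other direction, M\'ath\'e
\cite{Ma} used the integer lattice to build a set of dimension $\frac d6$ with a null
angle set. See \cite{HKK} for the related problem of finding a prescribed angle.

The exponent $\frac d2$ is also the one in Falconer's distance conjecture \cite{Fa}, which
was recently proved in \cite{OA}; see also \cite{ILL}. To our knowledge, even positivity
of $\hd\mathcal A(E)$ has been known for general sets only when $\hd E\ge\frac d2-O(1)$.
Our main result reaches $\frac d3$.

\begin{theorem}\label{main}
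Let $E\subset\R^d$ be compact, with $s=\hd E>\frac d3+4$. Then
\[
\hd\mathcal A(E)\ge\min\Big\{1,\frac{3s-8}{2d+8}\Big\}>\frac12 .
\]
\end{theorem}

\subsection{Sharpness of results}

The threshold in Theorem \ref{main} is optimal up to an additive constant.

\begin{theorem}\label{sharp}
For every $0<s<\lfloor d/3\rfloor-2$ there is a compact $E\subset\R^d$ with
$\hd E\ge s$ and $\hd\mathcal A(E)=0$.
\end{theorem}

Thus the least possible dimension of $\mathcal A(E)$ jumps from $0$ to more than
$\frac12$ as $\hd E$ crosses a window of bounded length around $\frac d3$.

\begin{remark}
Theorem \ref{sharp} asymptotically doubles M\'ath\'e's lower bound for the positive
measure problem of \cite{IMP}. The threshold for that problem is now between
$\lfloor d/3\rfloor-2$ and $d/2$. We expect it to be $d/3+O(1)$, but we do not prove
positive measure here.
\end{remark}

\subsection{Application to distance sets}

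The same method gives a nearly sharp bound for distance sets in the whole range
below the Falconer exponent. The extra hypothesis rules out flat configurations of
the kind used for Theorem \ref{sharp}.

\begin{theorem}\label{dist}
Let $\mu$ be a probability measure on a compact set $E\subset\R^d$, $d\ge2$, and let
$s,\kappa>0$. Suppose that every ball of radius $r$ has measure $\lesssim r^s$, and that
the $r$-neighborhood of every hyperplane has measure $\lesssim r^\kappa$. Then
\[
\hd\Delta(E)\ge\min\Big\{1,\frac{2s}{d+1}\Big\}.
\]
\end{theorem}

The bound does not depend on $\kappa$. Falconer's lattice example \cite{Fa} is a product
of $d$ subsets of the line of dimension $s/d$. It therefore satisfies the hypotheses
with any exponent less than $s$, and its distance set has dimension at most $2s/d$.

For comparison, the observation that $d$ distances locate a point only suggests the
exponent $s/d$. The bounds $s-\frac{d-1}2$ of \cite{Fa} and $\frac{2d+1}{d+1}s-(d-1)$ of
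\cite{DORZ} need no assumption on hyperplanes, but are void for $s\le\frac{d-1}2$. See
\cite{SW,CS} for further results near $d/2$. Theorem \ref{dist} is a fractal counterpart
of the theorem of Solymosi and Vu \cite{SV} on distinct distances in homogeneous sets.

\subsection{The key tools}

We measure size by Kolmogorov complexity, as in \cite{LS,CS}, and take a limit which
removes all error terms.

Fix integers $N_\nu\to\infty$, a non-principal ultrafilter on the indices $\nu$, and an
oracle. An \emph{object} is a sequence $a=(a_\nu)$ of finite tuples of rationals, where
$a_\nu$ has bit length $O(N_\nu)$. Let $K(a\mid b)$ be the ultralimit of $N_\nu^{-1}$ times
the Kolmogorov complexity of $a_\nu$ given $b_\nu$, $\nu$, $N_\nu$ and the oracle.
Symmetry of information \cite{LV} gives
\[
K(a,b\mid e)=K(b\mid e)+K(a\mid b,e),\qquad K(a\mid b,e)\le K(a\mid e).
\]
We say that $b$ \emph{determines} $a$ if $K(a\mid b)=0$. Objects are \emph{independent
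over} $\omega$ if their joint complexity given $\omega$ is the sum of their complexities
given $\omega$. By the chain rule, they stay independent if we adjoin to $\omega$ anything
determined by $\omega$ and just one of them.

Scalar objects, identified along the ultrafilter, form a field. For a scalar or a
vector put $\ord a=-\lim N_\nu^{-1}\log_2|a_\nu|$. Let $\OO$ be the ring of scalars with
$\ord a\ge0$, and let $\F=\OO/\{\ord a>0\}$ be its residue field. Since
$\ord(a\cdot a)=2\ord a$,
\begin{equation}\label{aniso}
v\cdot v\ne0\qquad\text{for every nonzero }v\in\F^d .
\end{equation}
Write $\delta^t=(2^{-\lfloor tN_\nu\rfloor})$, and let $[a]_t$ be $a$ rounded down to the grid
of mesh $\delta^t$. We call $t$ the \emph{depth}. If $\ord(a-a')\ge t$, then $a'$ determines
$[a]_t$. For $a\in\OO^m$ and $t\le t'$ we have $K([a]_0)=0$ and
$K([a]_{t'}\mid[a]_t)\le m(t'-t)$.

\begin{definition}
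Let $c:[0,1]\to[0,1]$ be measurable. A \emph{configuration with profile $c$} consists of
an object $\omega$ and two or three points of $\OO^d$, independent over $\omega$, such that
the squared distance $D$ between any two of the points satisfies
\begin{equation}\label{profile}
K([D]_{t'}\mid[D]_t,\omega)\le\int_t^{t'}c,\qquad 0\le t\le t'\le1 .
\end{equation}
For a point $x$ of the configuration, $\Omega^x$ is the object formed by $\omega$, the other
points, and the numbers $[D]_1$.
\end{definition}

Our first tool says that small distance sets force orthogonality. One should think of
$V_p^x(\sigma)$ below as the space of directions in which the underlying set, seen at
scale $\delta^p$ near $x$, has dimension at least $\sigma$ per coordinate.

\begin{theorem}\label{orth}
Consider a configuration with profile $c$, and let $\eta>0$. There are a countable field
$\F_0\subset\F$ and, for each point $x$, subspaces $V_p^x(\sigma)\subset\F_0^d$, measurable in
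$(p,\sigma)\in(0,1]^2$ and decreasing in $\sigma$, with the following properties.
\begin{enumerate}
\item[(i)] For $0\le t\le 1$,
$\int_0^t\int_0^1\dim V_p^x(\sigma)\,d\sigma\,dp\ge K([x]_t\mid\Omega^x)-\eta$.
\item[(ii)] For two different points $x,y$ and almost every $(p,q)$ with $p+q<1$,
\[
V_p^x(\sigma)\perp V_q^y(\tau)\quad\text{whenever}\quad c(p+q)<\min\{1,\sigma+\tau\}.
\]
\end{enumerate}
\end{theorem}

The second tool adds up the contributions of different depths. It is a weighted
relative of Mann's theorem \cite{Mann} and of its continuous version due to Macbeath
\cite{Mac}. Supports of functions are always essential supports.

\begin{theorem}\label{mann}
Let $a,b,c:[0,\ell]\to[0,1]$ be measurable and $h<1$. Suppose that
$\int_t^\ell c\le h(\ell-t)$ for all $t$, and that for almost every $(p,q)$ with $p+q<\ell$,
\begin{equation}\label{local}
a(p)b(q)>0\quad\Longrightarrow\quad c(p+q)\ge\min\{1,a(p)+b(q)\}.
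\end{equation}
Suppose also that $a\le c$ and $b\le c$ almost everywhere; this is automatic if
$0\in\supp a\cap\supp b$. Then $\int_0^\ell(a+b)\le h\ell$.
\end{theorem}

\section{Proof of Theorem \ref{main}}

We start with three constructions that are also needed later. The first is a form of
the typization argument from algorithmic information theory; compare \cite{RSV}.

\begin{lemma}\label{copy}
Let $a,b,e$ be objects. Fix finitely many decidable conditions satisfied by $(a,b)$, and
countably many maps $G$, each computable with $O(\log N_\nu)$ bits of advice. There is an
object $a'$, independent of $e$ over $b$, such that $(a',b)$ satisfies the conditions and
$K(G(a',b))=K(G(a,b))$ for every $G$.
\end{lemma}

\begin{proof}
First take finitely many maps, including the identity, and work at one index $\nu$ with
unnormalized complexities. Let $S$ consist of the $a'$, no longer than $a$, that satisfy
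the conditions and, for each $G$,
\[
K(G(a',b))\le K(G(a,b)),\qquad K(a',b\mid G(a',b))\le K(a,b\mid G(a,b)).
\]
This set contains $a$ and can be enumerated from $b$ and $O(\log N_\nu)$ bits. Hence
$\log_2|S|\ge K(a\mid b)-O(\log N_\nu)$, and some $a'\in S$ has
$K(a'\mid b,e)\ge K(a\mid b)-O(\log N_\nu)$. In the limit, the chain rule forces equality in
all these inequalities. For countably many maps, let the number in use grow slowly
with $\nu$.
\end{proof}

We call $a'$ a \emph{copy of $a$ over $b$}. We always take $e$ to be everything chosen so
far, and the maps $G$ to include all those occurring in the argument. Roundings at a
countable dense set of depths suffice, by continuity.

\begin{lemma}\label{discr}
Let $\mu$ be a compactly supported probability measure with $\mu(B_r)\lesssim r^s$. Let
$Q_i$ be two or three closed balls of positive measure, and $f$ a computable Lipschitz
function near $\prod Q_i$ with $\hd f(\prod(Q_i\cap\supp\mu))<h$. Then one can choose
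$N_\nu$, an oracle, finite sets $\mathcal X_i$ listed by the oracle at each index, and
independent points $x_i\in\mathcal X_i$, as follows.
\begin{enumerate}
\item[(a)] $\mathcal X_i$ lies within $O(2^{-N_\nu})$ of $Q_i$. The proportion of it in any
set is at most $N_\nu^{O(1)}$ times the measure of the $O(2^{-N_\nu})$-neighborhood of
that set.
\item[(b)] $K(x_i)=\lim N_\nu^{-1}\log_2|\mathcal X_i|$, and $K([x_i]_t)\ge st$ for $t\le1$.
\item[(c)] Let $\varphi$ be the value of $f$ at these points, computed to within
$2^{-N_\nu}$. There is $c:[0,1]\to[0,1]$ with $K([\varphi]_t)=\int_0^tc$ and
\begin{equation}\label{KT}
\int_t^1c\le h(1-t),\qquad 0\le t\le1 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $h'<h$ exceeding the dimension of the image. Cover the image by small dyadic
intervals $I$ with $\sum|I|^{h'}<1$ and pigeonhole the length. For infinitely many $N$ we
get at most $2^{h'N}$ intervals of length $2^{-N}$ whose preimage in $\prod Q_i$ has product
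measure at least $N^{-2}$. Sort the dyadic $2^{-N}$-cubes into $O(N)$ classes of comparable
mass, discarding those of mass below $2^{-2dN}$, and pigeonhole again. This gives sets
$\mathcal X_i$ of corners of cubes which satisfy (a), such that $f$ maps a proportion
$N^{-O(1)}$ of $\prod\mathcal X_i$ to within $O(2^{-N})$ of the intervals.

Let the oracle list these sets and intervals, and choose a tuple of maximal complexity
in that part of $\prod\mathcal X_i$. Its entries are independent and have the complexity
stated in (b). By (a), $K(x_i\mid[x_i]_t)\le K(x_i)-st$, which completes (b).

The function $g(t)=K([\varphi]_t)$ is increasing and $1$-Lipschitz, with $g(0)=0$ and
$g(1)\le h'$. Let $n$ minimize $g(t)-ht$ on $[0,1]$. Then $n>0$ and
$g(n)-g(t)\le h(n-t)$ for $t\le n$. Replacing $N_\nu$ by $\lfloor nN_\nu\rfloor$ gives (c) and
preserves (a) and (b).
\end{proof}

The third construction turns Theorem \ref{orth} into scalar inequalities. Fix a complete
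flag $0=L_0\subset L_1\subset\dots\subset L_d=\F_0^d$ and two points $x,y$ of a configuration.
Define
\begin{equation}\label{coords}
\begin{aligned}
a_i(p)&=|\{\sigma\in(0,1]:V_p^x(\sigma)\cap L_i\not\subset L_{i-1}\}|,\\
b_i(q)&=|\{\tau\in(0,1]:V_q^y(\tau)\cap L_{i-1}^\perp\not\subset L_i^\perp\}|.
\end{aligned}
\end{equation}
These sets are initial intervals, and
\begin{equation}\label{sums}
\sum_ia_i(p)=\int_0^1\dim V_p^x(\sigma)\,d\sigma,\qquad
\sum_{i>k}b_i(q)=\int_0^1\dim\big(V_q^y(\tau)\cap L_k^\perp\big)\,d\tau .
\end{equation}
A vector of $L_i\setminus L_{i-1}$ is never orthogonal to a vector of
$L_{i-1}^\perp\setminus L_i^\perp$. So by Theorem \ref{orth}(ii), \emph{each pair $(a_i,b_i)$
satisfies \eqref{local} with $\ell=1$}.

\medskip
We turn to Theorem \ref{main}. Let $\mu$ be a probability measure on $E$ with
$\mu(B_r)\lesssim r^s$, $s>0$, and suppose that $\hd\mathcal A(E)<h$ with $\frac12\le h<1$. By
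Frostman's lemma, it suffices to prove
\begin{equation}\label{goal}
3s-8\le h(2d+8).
\end{equation}

\smallskip\noindent\emph{Step 1: from angles to distances.}
With $D_1=|x-y|^2$, $D_2=|x-z|^2$ and $D_3=|y-z|^2$, we have
$\cos\theta(x,y,z)=(D_1+D_2-D_3)/(2\sqrt{D_1D_2})$. The three partial derivatives of this
expression are nonzero unless there is a right angle at $y$ or $z$. Take three points of
$\supp\mu$, labelled so that this does not happen, and small balls $Q_i$ around them. Lemma
\ref{discr} with $f=\cos\theta$ gives points $x,y,z$ and a function $c$.

Let $x^*\in\mathcal X_1$ be a copy of $x$ over $(y,z)$, and choose $y^*,z^*$ in the same way.
The six points are independent. Let $\omega$ consist of $x^*,y^*,z^*$ and the roundings to
depth $1$ of
\[
|x^*-y|^2,\quad|x^*-z|^2,\quad|y^*-x|^2,\quad|y^*-z|^2,\quad|z^*-x|^2,\quad|z^*-y|^2 .
\]
Each of these numbers involves only one unstarred point, so $x,y,z$ are independent over
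$\omega$. Given $\omega$, the roundings of $|y-z|^2$ and of $\cos\theta(x^*,y,z)$ to a depth
$t\le1$ determine each other. Hence \eqref{profile} holds for $|y-z|^2$, and likewise for the
other two pairs. We have a configuration with profile $c$.

Only four entries of $\Omega^x$ involve $x$. Two have complexity at most $1$, and two have
complexity at most $h$ given $\omega$. Thus
\begin{equation}\label{frost}
K([x]_t\mid\Omega^x)\ge st-2-2h,
\end{equation}
and the same holds for $y$ and $z$. Apply Theorem \ref{orth} with a small $\eta$.

\smallskip\noindent\emph{Step 2: the flag.}
Put $V_p=\bigcup_\sigma V_p^x(\sigma)$. Given $L_{i-1}$, let $p_i$ be the essential infimum of
$\{p:V_p\not\subset L_{i-1}\}$. Since $\F_0$ is countable, some $v\notin L_{i-1}$ lies in $V_p$
for a positive measure set of $p\le p_i+\eta$. Put $L_i=L_{i-1}+\F_0v$. If
$\{p:V_p\not\subset L_{i-1}\}$ is null, put $p_i=1$ and choose any $L_i$. Then
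$p_1\le\dots\le p_d$, the function $a_i$ vanishes almost everywhere on $[0,p_i]$, and
$\min\supp a_i\le p_i+\eta$ if $p_i<1$. Let $b_i'$ be defined like $b_i$, with $z$ in place of $y$.

\smallskip\noindent\emph{Step 3: the coordinates used by $x$.}
We claim that if $p_i<\frac12$, then
\begin{equation}\label{used}
\int_0^{1/2}a_i+\int_{p_i}^{1-p_i}b_i\le h(1-2p_i)+2\eta,
\end{equation}
and similarly for $b_i'$. At a cost of $2\eta$ we may replace $p_i$ by
$p=\min\{\min\supp a_i,\frac12\}$. If $b_i$ vanishes almost everywhere on $[p,1-p]$, the
left side is at most $\frac12-p\le h(1-2p)$. Otherwise let $q<1-p$ be the least point of
the support of $b_i1_{[p,1-p]}$. Theorem \ref{mann}, applied to $a_i(p+\cdot)$, $b_i(q+\cdot)$
and $c(p+q+\cdot)$, gives
\[
\int_p^{1-q}a_i+\int_q^{1-p}b_i\le h(1-p-q).
\]
The rest of $\int_0^{1/2}a_i$ is at most $(q-\frac12)_+\le\frac12(q-p)\le h(q-p)$. This proves
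\eqref{used}.

\smallskip\noindent\emph{Step 4: the other coordinates.}
For every $k$ and almost every $t$,
\begin{equation}\label{unused}
\sum_{i>k}\big(b_i(t)+b_i'(1-t)\big)\le d-k .
\end{equation}
Indeed, by \eqref{KT} and Fubini's theorem there are $n<1$, arbitrarily close to $1$, such
that $c(n)<1$ and Theorem \ref{orth}(ii) holds for $y,z$ at $(t,n-t)$ for almost every
$t<n$. Then $V_t^y(\tau)\cap L_k^\perp$ and $V_{n-t}^z(1-\tau)\cap L_k^\perp$ are orthogonal. By
\eqref{aniso} they meet trivially, so their dimensions add up to at most $d-k$. Integrate
in $\tau$, use \eqref{sums}, and let $n\to1$, using continuity of translation in $L^1$.

\smallskip\noindent\emph{Step 5: summation.}
Apply \eqref{unused} with $k=k(t)=\#\{i:p_i<\min(t,1-t)\}$. Note that
$\Lambda:=\int_0^1k(t)\,dt=\sum_i(1-2p_i)_+\le d$. Together with \eqref{used}, this gives
\[
\sum_i\Big(2\int_0^{1/2}a_i+\int_0^1b_i+\int_0^1b_i'\Big)
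\le(d-\Lambda)+2h\Lambda+4d\eta\le2hd+4d\eta .
\]
By \eqref{sums}, Theorem \ref{orth}(i) and \eqref{frost}, the left side is at least
$3s-4(2+2h+\eta)$. Letting $\eta\to0$ proves \eqref{goal}. \qed

\section{Proof of Theorem \ref{orth}}\label{s:orth}

\subsection{Local dimensions}

Let $x\in\OO^d$ and let $\Omega$ be an object. A subspace $V\subset\F^d$ is \emph{defined over}
$\Omega$ if $\Omega$ determines a matrix $u$ over $\OO$ whose rows reduce to a basis of
$V^\perp$. In this case put
\[
\Phi_V(t,t')=K([ux]_{t'}\mid[x]_t,\Omega),\qquad0\le t\le t'\le1 .
\]
Then $0\le\Phi_V(t,t')\le d(t'-t)$, and the chain rule gives
$\Phi_V(t,t'')\ge\Phi_V(t,t')+\Phi_V(t',t'')$.

Let $\Psi(I)$ be the infimum of $\sum\Phi_V$ over finite partitions of an interval $I$. It is
additive and Lipschitz, so it is the integral of a bounded function, which we call
$A_t(\F^d/V)$. The function $\Phi_V-\Psi$ is nonnegative and superadditive. Its sum over a
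suitable partition of $[0,1]$ is as small as we like, and so is its sum over any disjoint
intervals subordinate to that partition. By Vitali's covering theorem, its right
derivative vanishes almost everywhere. Thus
\begin{equation}\label{density}
\Phi_V(t,t')\ge\int_t^{t'}A_r(\F^d/V)\,dr,\qquad
\lim_{\eps\downarrow0}\frac{\Phi_V(t,t+\eps)}\eps=A_t(\F^d/V)\ \text{ for a.e. }t .
\end{equation}
Another choice of $u$ has the form $gu+u''$, with $g$ invertible over $\OO$ and
$\ord u''>0$. It gives the same $\Phi_V(t,t+\eps)$ for small $\eps$, so $A_t$ depends only
on $V$.

For $V'\subset V$ put $A_t(V/V')=A_t(\F^d/V')-A_t(\F^d/V)$ and $A_t(V)=A_t(V/0)$. If $u'$
corresponds to $V'$, then almost everywhere
\[
A_t(V/V')=\lim_{\eps\downarrow0}\eps^{-1}K([u'x]_{t+\eps}\mid[ux]_{t+\eps},[x]_t,\Omega).
\]
This formula gives the following properties, for almost every $t$.
\begin{enumerate}
\item[(L1)] $0\le A_t(V/V')\le\dim(V/V')$, and $\int_0^tA_r(\F^d)\,dr=K([x]_t\mid\Omega)$.
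\item[(L2)] $A_t(V/(V\cap W))\le A_t((V+W)/W)$.
\item[(L3)] Adjoining an object to $\Omega$ does not increase $A_t(V/V')$. It leaves
$A_t(V/V')$ unchanged if the object is independent of $x$ over $\Omega$.
\end{enumerate}
For (L2), extend a basis of $V^\perp\cap W^\perp$ to bases of $V^\perp$ and $W^\perp$. The two
sides then measure the same functionals, with more conditioning on the left.

In a configuration, we write $A$ for the local dimensions of $x$ relative to $\Omega^x$, and
$B$ for those of another point $y$ relative to $\Omega^y$. We need two facts, proved in the
next two sections. In both, $V'\subset V$ are defined over $\omega$.

\begin{proposition}\label{thin}
Let $J\subset(0,1)$ be an open interval, and suppose that $B_t(V/V')>0$ on a positive
measure subset of $J$. One can adjoin to $\omega$ a vector of $\OO^d$ of arbitrarily small
complexity, with residue $v\in V\setminus V'$, so that the result is a configuration with
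profile $c$ in which, for some $q\in J$,
\begin{equation}\label{thineq}
A_p(\F^d/v^\perp)\le c(p+q)\qquad\text{for a.e. }p<1-q .
\end{equation}
\end{proposition}

\begin{proposition}\label{rankone}
If $\dim(V/V')=1$, then $a(p)=A_p(V/V')$ and $b(q)=B_q(V'^\perp/V^\perp)$ satisfy
\eqref{local} with $\ell=1$.
\end{proposition}

\subsection{Closing up}

We apply Proposition \ref{thin} countably many times, adjoining vectors of total
complexity at most $\eta$. Let $\F_0$ be the field generated by the coordinates of their
residues. Each subspace of $\F_0^d$, identified with its span over $\F$, is defined over
$\omega$ from some stage on. By dovetailing, we arrange to visit every ordered pair of
points, every pair $V'\subset V\subset\F_0^d$ and every rational interval $J$. We apply the
proposition whenever its hypothesis holds at the time of the visit.

By (L3) the local dimensions decrease. From now on $A$ and $B$ denote their limits. These
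satisfy (L1) and (L2), except that the integral in (L1) may have dropped by $\eta$. For
almost every $(p,q)$ with $p+q<1$, and every $\bar c$ with $c(p+q)<\bar c<1$, the following
statements hold for all $V'\subset V\subset\F_0^d$, and also with $x$ and $y$ exchanged.
\begin{enumerate}
\item[(T)] If $B_q(V/V')>0$, then $A_p(\F^d/v^\perp)\le\bar c$ for some $v\in V\setminus V'$.
\item[(R)] If $\dim(V/V')=1$ and both $A_p(V/V')$ and $B_q(V'^\perp/V^\perp)$ are positive,
then their sum is at most $\bar c$.
\end{enumerate}
Statement (R) follows from Proposition \ref{rankone} at the finite stages. For (T),
consider a density point $q$ of the set where $B(V/V')>0$. Every rational interval around
$q$ met the hypothesis of Proposition \ref{thin} when it was visited. So \eqref{thineq}
holds for pairs $(v_j,q_j)$ with $q_j\to q$. Along a subsequence, $c(p+q_j)\to c(p+q)$ for
almost every $p$. Fubini's theorem gives (T).

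\subsection{Induction on subspaces}

Fix such $p,q,\bar c$, and drop the subscripts. Call a pair $V'\subset V$ a \emph{block}. Its
\emph{$x$-part} is $V/V'$, measured by $A$, and its \emph{$y$-part} is $V'^\perp/V^\perp$,
measured by $B$. A part is \emph{sparse} if each of its subspaces of dimension $k$ has local
dimension at most $\bar ck$. It is \emph{spanning} if each of its nonzero quotients has
positive local dimension.

\begin{lemma}\label{blocks}
If one part of a block is spanning, then the other is sparse. If both parts are sparse,
then
\begin{equation}\label{blockineq}
A(V/V')+B(V'^\perp/V^\perp)\le\bar c\,\dim(V/V').
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the $y$-part is spanning, and let $V'\subsetneq U\subset V$. Then
$B(V'^\perp/U^\perp)>0$, and (T) gives $v\in V'^\perp\setminus U^\perp$ with
$A(\F^d/v^\perp)\le\bar c$. The space $U\cap v^\perp$ contains $V'$ and has codimension one in
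$U$. By (L2), $A(U/(U\cap v^\perp))\le\bar c$. Induction on $\dim U$ shows that the $x$-part is
sparse. The other case is symmetric.

We prove \eqref{blockineq} by induction on $\dim(V/V')$. If either term is zero, it follows
from sparsity. So assume that both are positive. In dimension one use (R). Otherwise,
(T) and (L2) give, as above, a hyperplane $U$ of $V$ which contains $V'$ and has
$A(V/U)\le\bar c$. Let $W$ be a minimal subspace with $V'\subset W\subset U$ and $A(U/W)=0$.

Suppose that $W\ne V'$. In the block $W\subset V$, the $x$-part has total local dimension at
most $\bar c$, and the $y$-part is a subspace of the original $y$-part. Both are sparse. In
the block $V'\subset W$, the $x$-part is a subspace of the original $x$-part, hence sparse.
It is spanning by the minimality of $W$, so the $y$-part is sparse too. Adding the
inequalities for these two smaller blocks gives \eqref{blockineq}.

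If $W=V'$, then $A(V/V')\le\bar c$. Repeating the argument with $x$ and $y$ exchanged, we
either finish or find that $B(V'^\perp/V^\perp)\le\bar c$. The sum is then at most
$2\bar c\le\bar c\dim(V/V')$.
\end{proof}

\subsection{The subspaces}

We use a filtration of Harder--Narasimhan type \cite{HN}. Put
$f(V)=A_p(V)-\sigma\dim V$ and $m(\sigma)=\sup f$. By (L2),
$f(V+W)+f(V\cap W)\ge f(V)+f(W)$.

Let $k$ be the largest dimension in which the supremum of $f$ equals $m(\sigma)$. In higher
dimensions $f\le m(\sigma)-\gamma$ for some $\gamma>0$. Two different $k$-dimensional spaces
cannot both have $f>m(\sigma)-\gamma/2$, since their sum would have $f>m(\sigma)-\gamma$. So
there is exactly one maximizer of dimension $k$. This is $V_p^x(\sigma)$. It is measurable
in $(p,\sigma)$ because there are countably many subspaces.

By maximality, $V=V_p^x(\sigma)$ satisfies
\begin{equation}\label{slope}
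A_p(V/U)\ge\sigma\dim(V/U)\qquad\text{for all }U\subset V .
\end{equation}
If $\sigma'>\sigma$ and $V_p^x(\sigma')\not\subset V$, then \eqref{slope} and (L2) give
$f(V+V_p^x(\sigma'))>f(V)$, which is impossible. So the spaces decrease in $\sigma$. The
function $m$ is convex, with derivative $-\dim V_p^x(\sigma)$ almost everywhere, and
$m(0)=A_p(\F^d)$, $m(1)=0$. This proves (i).

For (ii), choose $c(p+q)<\bar c<\min\{1,\sigma+\tau\}$. Put $V=V_p^x(\sigma)$, $W=V_q^y(\tau)$
and $V'=V\cap W^\perp$, so that $V'^\perp=V^\perp+W$. For $V^\perp\subset U\subset V'^\perp$, (L2) and
\eqref{slope} give
\[
B(V'^\perp/U)\ge B(W/(W\cap U))\ge\tau\dim(V'^\perp/U).
\]
Together with \eqref{slope}, this shows that both parts of the block $V'\subset V$ are
spanning. Lemma \ref{blocks} gives $(\sigma+\tau)\dim(V/V')\le\bar c\dim(V/V')$. Hence $V'=V$,
that is, $V\perp W$. \qed

\begin{remark}\label{extra}
We may include in $\F_0^d$ the residues $v$ of finitely many vectors determined by the
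original $\omega$. By \eqref{slope}, (L2) and (L3), $V_p^x(\sigma)\perp v$ whenever $\sigma$ exceeds
the original value of $A_p(\F^d/v^\perp)$.
\end{remark}

\section{Proof of Proposition \ref{thin}}

\begin{lemma}\label{difference}
Let $x,y$ be two points of a configuration. Let $y'\in\OO^d$ be independent, over
$(\omega,y)$, of the tuple of remaining points. Suppose that $D'=|x-y'|^2$ satisfies
\eqref{profile} and that $q=\ord(y'-y)<1$. Let $v$ be the residue of $w=\delta^{-q}(y'-y)$.
Then, for any $\eta>0$, adjoining $[w]_\eta$ to $\omega$ gives a configuration with profile $c$
in which \eqref{thineq} holds.
\end{lemma}

\begin{proof}
The pair $(y,y')$ and the remaining points are independent over $\omega$, and $[w]_\eta$ is
determined by that pair. So we still have a configuration.

With $D=|x-y|^2$ we have $D'=D-2\delta^qw\cdot x+|y'|^2-|y|^2$. Recall that $\Omega^x$ contains
$y$ and $[D]_1$. Let $p+q+\eps\le1$. Given $(\Omega^x,y')$, the object $[D']_{p+q+\eps}$
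determines $[w\cdot x]_{p+\eps}$, and $[x]_p$ determines $[D']_{p+q}$. Therefore
\[
K([w\cdot x]_{p+\eps}\mid[x]_p,\Omega^x,y')
\le K([D']_{p+q+\eps}\mid[D']_{p+q},\omega)\le\int_{p+q}^{p+q+\eps}c .
\]
This is \eqref{thineq} relative to $(\Omega^x,y')$. Since $x$ and $y'$ are independent over
$(\Omega^x,[w]_\eta)$, (L3) finishes the proof.
\end{proof}

As $K([w]_\eta)\le d\eta$, it remains to find such a $y'$ with $q\in J$ and
$v\in V\setminus V'$. Let $u,u'$ be matrices corresponding to $V,V'$. By \eqref{density} and
the Lebesgue differentiation theorem, there are $t_0<t_1$ in $J$ with
\[
K([y]_{t_1}\mid[y]_{t_0},\pi,\Omega^y)>\int_{t_0}^{t_1}B_t(V')\,dt,
\qquad\text{where }\pi=[uy]_{t_1}.
\]
Let $B'$ denote the local dimensions of $y$ relative to $(\Omega^y,\pi)$. The left side is
$\int_{t_0}^{t_1}B_t'(\F^d)\,dt$, and $B'(V')\le B(V')$. So $B'(\F^d/V')>0$ on a positive measure
subset of $(t_0,t_1)$. By \eqref{density}, there is $q\in(t_0,t_1)$ with
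\begin{equation}\label{immediate}
K([u'y]_{q+\eps}\mid[y]_q,\pi,\Omega^y)>0\qquad\text{for all }\eps>0 .
\end{equation}

Let $e$ consist of $\omega,u,u',[y]_q,\pi$ and the points other than $y$. Let $y'$ be a copy of
$y$ over $e$ with $[y']_q=[y]_q$ and $[uy']_{t_1}=\pi$. Then $|x-y'|^2$ satisfies \eqref{profile}.
Also
\[
K(y'\mid e,y)=K(y\mid e)=K(y\mid\omega,[y]_q,\pi)=K(y'\mid\omega,[y]_q,\pi)\ge K(y'\mid\omega,y),
\]
which is the independence required in Lemma \ref{difference}.

The vector $w=\delta^{-q}(y'-y)$ lies in $\OO^d$, and $\ord(uw)\ge t_1-q>0$. So its residue $v$
lies in $V$. If $v\in V'$, then $\ord(u'w)>0$, and $(e,y)$ determines $[u'y']_{q+\eps}$ for
small $\eps$. But
\[
K([u'y']_{q+\eps}\mid e,y)=K([u'y']_{q+\eps}\mid e)=K([u'y]_{q+\eps}\mid e)>0
\]
by \eqref{immediate}. Hence $v\notin V'$. In particular $v\ne0$, so $\ord(y'-y)=q$. \qed

\section{Proof of Proposition \ref{rankone}}

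This is where sum-product theory enters. A nonempty family of dyadic $\rho$-squares is a
\emph{$(\rho,t,C)$-set} if every ball of radius $r\ge\rho$ meets at most a proportion $Cr^t$ of
them. A \emph{dyadic $\rho$-tube} is the union of the lines whose slope and intercept lie in a
given dyadic $\rho$-square, with slopes in $[-1,1]$. Tubes are identified with these squares.

\begin{theorem}[Ren and Wang {\cite[Theorem 4.1]{RW}}]\label{RW}
For $\beta\in(0,1]$, $t\in(0,2]$ and $\gamma>0$ there is $\eta_0>0$ such that the following holds
for small dyadic $\rho$. Let $\mathcal P$ be a $(\rho,t,\rho^{-\eta_0})$-set in $[0,1)^2$. Suppose that
each of its squares is met by a $(\rho,\beta,\rho^{-\eta_0})$-set of $M$ tubes from a family
$\mathcal T$. Then $|\mathcal T|\gtrsim M\rho^{-\min\{t,(\beta+t)/2,1\}+\gamma}$.
\end{theorem}

We deduce a variant of the $ABC$ sum-product theorem of Orponen and Shmerkin \cite{OS}. The
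passage from complexities to sets follows the enumeration argument used in \cite{CS}.

\begin{lemma}\label{planar}
Let $\alpha,\beta\in(0,1]$ and $0\le\bar c<\min\{1,\alpha+\beta\}$. There is $\eta>0$ with the following
property. Let $P=(P^1,P^2)\in\OO^2$ and $b\in\OO$ be independent over $\Omega$, and put
$e=P^1-bP^2$. Suppose that $\eps>0$ and that for all $0\le\lambda\le\eps$,
\[
K([P]_\lambda\mid[e]_\lambda,b,\Omega)\ge\alpha\lambda-\eta\eps,\qquad
K([b]_\lambda\mid\Omega)\ge\beta\lambda-\eta\eps .
\]
Then $K([e]_\eps\mid b,\Omega)>\bar c\eps$.
\end{lemma}

\begin{proof}
We suppress $\Omega$. Replace $b$ by $b-[b]_0$, and $P$ by the fractional part of
$(P^1-[b]_0P^2,P^2)$. The complexities in the statement do not change, so we may assume that
$P\in[0,1)^2$ and $b\in[0,1)$.

Put $g(\lambda)=K([e]_\lambda\mid b)$, and suppose that $g(\eps)\le\bar c\eps$. By independence,
$g(\lambda)=K([e]_\lambda\mid[b]_\lambda)$ and $K([P]_\lambda)\ge g(\lambda)+\alpha\lambda-\eta\eps$.

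Let $3\gamma=\min\{\alpha,\frac12(\alpha+\beta-\bar c),1-\bar c\}$. Choose $\eta_0<1$ which works in
Theorem \ref{RW} for every multiple $t$ of $\gamma$ in $(0,2]$. Put $\kappa=\eta_0/10$ and
$\eta=\kappa^{2+1/\kappa}$. The numbers
\[
m_i=\min\{g(\lambda)/\lambda:\kappa^i\eps\le\lambda\le\eps\}\in[0,\bar c]
\]
decrease, so $m_i-m_{i+1}\le\kappa$ for some $i\le1/\kappa$. Let $\lambda$ attain the minimum
$m=m_i$. Then $\eta\eps\le\kappa\lambda$. Considering $r\ge\kappa\lambda$ and $r<\kappa\lambda$ separately, we
get $g(r)\ge mr-\kappa\lambda$ for $r\le\lambda$. Hence
\begin{equation}\label{twofrost}
K([P]_r)\ge(m+\alpha)r-2\kappa\lambda,\qquad
K([b]_r\mid[P]_\lambda)\ge\beta r-\kappa\lambda,\qquad0\le r\le\lambda .
\end{equation}

Work at one index, with $\rho=\delta^\lambda$. Call points $P'\in[0,1)^2$ and $b'\in[0,1)$ of the
$\rho$-grid \emph{partners} if the unnormalized complexities
\[
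K(P'\mid[P']_r),\qquad K(b'\mid[b']_r,P'),\qquad K(b',[P'^1-b'P'^2]_\lambda),
\]
for $r\in\kappa\lambda\mathbb Z\cap[0,\lambda]$, are at most their values at $([P]_\lambda,[b]_\lambda)$. Let $M$
be the largest power of $2$ not exceeding the number of partners of $[P]_\lambda$. Let
$\mathcal P$ be the set of points with at least $M$ partners. Both $\mathcal P$ and, given
$[P]_\lambda$, its set of partners are enumerable from $O(\log N_\nu)$ bits. Thus, along the
ultrafilter,
\[
|\mathcal P|\ge\delta^{-K([P]_\lambda)+o(1)},\qquad M\ge\delta^{-K([b]_\lambda\mid[P]_\lambda)+o(1)}.
\]
Select $M$ partners for each point of $\mathcal P$. The first two complexity bounds limit the
number of points, or of partners, in a cell of side $\delta^r$. With \eqref{twofrost} and the
chain rule, they show that $\mathcal P$ is a $(\rho,m+\alpha,\rho^{-5\kappa})$-set, and that the tubes
$(b',[P'^1-b'P'^2]_\lambda)$ selected at each $P'$ form a $(\rho,\beta,\rho^{-5\kappa})$-set. By the third
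bound and independence, there are at most $M\delta^{-g(\lambda)-o(1)}=M\rho^{-m-o(1)}$ tubes in all.

Theorem \ref{RW}, with $t$ the largest multiple of $\gamma$ not exceeding $m+\alpha$, now gives
\[
m\ge\min\{m+\alpha,\tfrac12(m+\alpha+\beta),1\}-2\gamma\ge m+\gamma,
\]
a contradiction.
\end{proof}

To prove the proposition, choose $R\in GL_d(\OO)$, determined by $\omega$, whose first $j-1$ rows
reduce to a basis of $V^\perp$ and whose first $j$ rows reduce to a basis of $V'^\perp$. Put
$\xi=Rx$ and $\zeta=R^{-T}y$, so that $x\cdot y=\sum_i\xi^i\zeta^i$. The rows of $R^{-T}$ with index
$\ge j$ reduce to a basis of $V$, and those with index $>j$ to a basis of $V'$.

Let $p$ and $q$ be Lebesgue points of the local dimensions involved, at which the limits in
\eqref{density} hold, and let $n=p+q<1$ be a Lebesgue point of $c$. Suppose that
$\alpha=A_p(V/V')$ and $\beta=B_q(V'^\perp/V^\perp)$ are positive. For small $\eps>0$ put
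\[
X=([x]_p,[\xi^{<j}]_{p+\eps}),\qquad Y=([y]_q,[\zeta^{>j}]_{q+\eps}).
\]
By the chain rule and \eqref{density}, uniformly for $0\le\lambda\le\eps$,
\begin{equation}\label{Xfrost}
\begin{aligned}
K([\xi^j]_{p+\lambda}\mid X,\Omega^x)
&\ge\Phi_{V'}(p,p+\lambda)+\Phi_V(p+\lambda,p+\eps)-\Phi_V(p,p+\eps)\\
&\ge\alpha\lambda-o(\eps).
\end{aligned}
\end{equation}
In the same way,
\begin{equation}\label{Yfrost}
K([\zeta^j]_{q+\lambda}\mid Y,\Omega^y)\ge\beta\lambda-o(\eps).
\end{equation}

Let $\tilde x$ be a copy of $x$ over $(\omega,R,y,X)$ with the same value of $X$. Then
$x,\tilde x,y$ are independent over $(\omega,X)$. Let $\tilde y$ be a point determined by
$(\omega,Y)$ with $\ord(y-\tilde y)\ge q$, whose coordinates $\tilde\zeta^i$, $i>j$, agree with those
of $y$ to order $q+\eps$. Put $D=|x-y|^2$, $\tilde D=|\tilde x-y|^2$ and
$\phi=|x-\tilde y|^2-|\tilde x-\tilde y|^2$. Then
\begin{equation}\label{expand}
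D=\tilde D+\phi-2\sum_i(\xi^i-\tilde\xi^i)(\zeta^i-\tilde\zeta^i).
\end{equation}
The term $i=j$ has order at least $n$, and the others have order at least $n+\eps$. Define
\[
\Omega=(\omega,X,Y,\tilde x,[\phi]_n,[\tilde D]_1),\qquad
P=\Big(\frac{\phi-[\phi]_n}{\delta^p\delta^q},\ \frac{2(\xi^j-\tilde\xi^j)}{\delta^p}\Big),\qquad
b=\frac{\zeta^j-\tilde\zeta^j}{\delta^q},
\]
and $e=P^1-bP^2$. By \eqref{expand}, given $\Omega$, the objects $[e]_\lambda$ and $[D]_{n+\lambda}$
determine each other for $0\le\lambda\le\eps$. So \eqref{profile} gives
\begin{equation}\label{upper}
K([e]_\eps\mid b,\Omega)\le c(n)\eps+o(\eps).
\end{equation}

We check the hypotheses of Lemma \ref{planar}. The points $x,y$ are independent over
$(\omega,X,Y,\tilde x)$. Given these data, $\phi$ depends only on $x$, and $\tilde D$ only on $y$. So
$P$ and $b$ are independent over $\Omega$.

Next, $x$ is independent of $(\tilde x,y)$ over $(\omega,X)$, and $\tilde x$ is a copy of $x$. With
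\eqref{Yfrost}, this gives
\[
\begin{aligned}
K([b]_\lambda\mid\Omega)&=K([\zeta^j]_{q+\lambda}\mid\omega,Y,\tilde x,[\tilde D]_1)\\
&=K([\zeta^j]_{q+\lambda}\mid\omega,Y,x,[D]_1)\ge\beta\lambda-o(\eps).
\end{aligned}
\]

Finally, by \eqref{expand}, the object $(\omega,X,\tilde x,y,[D]_1)$ determines $\Omega$, $b$ and
$[e]_\lambda$. Since $\tilde x$ is independent of $(x,y)$ over $(\omega,X)$, \eqref{Xfrost} gives
\[
K([P]_\lambda\mid[e]_\lambda,b,\Omega)\ge K([\xi^j]_{p+\lambda}\mid\omega,X,y,[D]_1)\ge\alpha\lambda-o(\eps).
\]
Letting $\eps\to0$ and comparing Lemma \ref{planar} with \eqref{upper}, we obtain
$c(n)\ge\min\{1,\alpha+\beta\}$. \qed

\section{Proof of Theorem \ref{mann}}

By \eqref{local}, Fubini's theorem and continuity of translation in $L^1$,
\begin{equation}\label{shift}
a\le c(\cdot+q)\ \text{ a.e. if }q\in\supp b,\qquad
b\le c(\cdot+p)\ \text{ a.e. if }p\in\supp a,
\end{equation}
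wherever the right sides are defined. This proves the remark in the statement.

Put $b^*(t)=b(\ell-t)$. Call $t\in[0,\ell]$ \emph{left-good} if $\int_u^ta\le h(t-u)$ for all
$u\le t$, and \emph{right-good} if $\int_t^ub^*\le h(u-t)$ for all $u\ge t$. By \eqref{shift} and
the hypotheses, the points of $\supp b^*\cup\{0,\ell\}$ are left-good and the points of
$\supp a\cup\{0,\ell\}$ are right-good. Let $T$ be the closed set of points with both
properties.

First we show that $a+b^*\le h$ almost everywhere on $T$. Let $t\in T\cap(0,\ell)$ be a Lebesgue
point of $a$ and $b^*$. Then $a(t)\le h$ and $b^*(t)\le h$, so we may assume that both are
positive. For almost every small $\eps$, \eqref{local} holds at $(t-r,\ \ell-t-\eps+r)$ for
almost every $r\in(0,\eps)$. For most such $r$, the values of $a$ and $b$ there are close to
$a(t)$ and $b^*(t)$. Thus $c(\ell-\eps)\ge\min\{1,a(t)+b^*(t)\}-o(1)$. Averaging in $\eps$ and
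using $h<1$ gives $a(t)+b^*(t)\le h$.

It remains to show that $\int_u^w(a+b^*)\le h(w-u)$ for each component $(u,w)$ of the
complement of $T$. If $a$ or $b^*$ vanishes almost everywhere on $(u,w)$, this holds because
$u,w\in T$. Otherwise put
\[
p_*=\sup(\supp a\cap(u,w)),\qquad t_*=\sup(\supp b^*\cap(u,w)).
\]
Suppose that $\supp b^*$ contains a point $t\in(u,p_*)$. Let $t'$ be the first point of
$\supp a$ in $[t,w)$. Since $t$ is left-good and $a$ vanishes between $t$ and $t'$, the point
$t'$ is left-good. It is also right-good, contradicting $t'\notin T$.

So within $(u,w)$, the function $a$ lives on $(u,p_*)$ and $b^*$ lives on $(p_*,t_*)$. Apply
\eqref{shift} with $q=\ell-t_*$ and $p=p_*$. We get
\[
\int_u^w(a+b^*)\le\int_{\ell-t_*+u}^{\ell-t_*+p_*}c+\int_{\ell-t_*+p_*}^{\ell}c
\le h(t_*-u)\le h(w-u),
\]
as required. \qed

\section{Proof of Theorem \ref{sharp}}

The construction is based on Lenz's observation that spheres in mutually orthogonal
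subspaces are at constant distance from one another; see \cite{Er}. Put
$k=\lfloor d/3\rfloor-2$, and write $\R^d=W_1\oplus W_2\oplus W_3$ orthogonally, with
$\dim W_i\ge k+2$.

The quantity $\|\mu\|=(\iint|x-y|^{-s}\,d\mu\,d\mu)^{1/2}$ is a Hilbert norm, since it is a weighted
$L^2$ norm of $\widehat\mu$. All measures below are positive, compactly supported and of finite
norm. To \emph{perturb} $\mu$ means to replace it by a measure of the same mass, arbitrarily
close in norm, and supported in an arbitrarily small neighborhood of $\supp\mu$.

\begin{lemma}\label{leaves}
Let $\Pi\subset\R^d$ be an affine subspace, and $\pi$ a polynomial map on $\Pi$ of rank at most
$\dim\Pi-k$. Any measure on $\Pi$ can be perturbed within $\Pi$ so that $\pi$ takes finitely many
values on its support.
\end{lemma}

\begin{proof}
Convolve with a bump function along $\Pi$. Then cut off smoothly near the null set where the
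rank of $\pi$ is not maximal, and restore the mass. By dominated convergence, these are
perturbations. The rank theorem and a partition of unity now give
$\mu=\int\mu_t\,d\lambda(t)$, where $\lambda$ is a probability measure and the $\mu_t$ have uniformly
bounded densities on uniformly smooth pieces of level sets of $\pi$. These pieces have
dimension at least $k>s$, so $\sup\|\mu_t\|<\infty$. For independent samples $t_1,\dots,t_J$ from
$\lambda$,
\[
\mathbb E\Big\|\mu-\frac1J\sum_j\mu_{t_j}\Big\|^2\le\frac1J\sup_t\|\mu_t\|^2 .
\]
The masses converge too, by the law of large numbers. Take $J$ large and renormalize.
\end{proof}

\begin{lemma}\label{triple}
Let $\mu_1,\mu_2,\mu_3$ have disjoint supports, and let $\gamma>0$. They can be perturbed so that,
for some neighborhoods $U_i$ of their supports, the Hausdorff content
$\mathcal H^\gamma_\infty(\theta(U_1\times U_2\times U_3))$ is less than $\gamma$.
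\end{lemma}

\begin{proof}
Apply Lemma \ref{leaves} to $\mu_i$, with $\Pi=\R^d$ and $\pi$ the projection onto $W_i^\perp$. Then
$\mu_i$ becomes a finite sum of pieces, each carried by a translate of $W_i$. From now on each
piece is perturbed only within its own translate, so the number of pieces stays fixed.

Take one piece of each $\mu_i$, carried by $\Pi_i$. Since $W_i\perp W_j$, there are quadratic
polynomials $f_{ij}$ such that
\[
|x-y|^2=f_{ij}(x)+f_{ji}(y),\qquad x\in\Pi_i,\ y\in\Pi_j,\ i\ne j .
\]
Apply Lemma \ref{leaves} in each $\Pi_i$ to the map $(f_{ij})_{j\ne i}$, which has rank at most
$2$. Triangles with one vertex in each of the three supports now have finitely many side
lengths, hence finitely many angles. By uniform continuity, small enough neighborhoods of
the three supports give a set of angles of arbitrarily small content.

Treat the finitely many triples of pieces one after another. Make each perturbation so small
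that the supports stay inside the neighborhoods already chosen. Summing over the triples
proves the lemma.
\end{proof}

List all quadruples $(Q_1,Q_2,Q_3,\gamma)$, where the $Q_i$ are disjoint closed rational balls and
$\gamma\in(0,1)$ is rational. Start with normalized Lebesgue measure $\mu^0$ on a ball, and a
compact neighborhood $E_0$ of its support.

At stage $m$, take disjoint closed balls $Q_i'$ containing the $Q_i$ in their interiors. Apply
Lemma \ref{triple} to the restrictions of $\mu^{m-1}$ to the $Q_i'$, and leave the rest of
$\mu^{m-1}$ unchanged. We obtain a probability measure $\mu^m$, supported in the interior of
$E_{m-1}$, with $\|\mu^m\|\le\|\mu^{m-1}\|+2^{-m}$. For a small enough compact neighborhood
$E_m\subset E_{m-1}$ of its support, the angles of $\prod(E_m\cap Q_i)$ have
$\mathcal H^\gamma_\infty$ content less than $\gamma$.

Put $E=\bigcap E_m$. A weak limit of the $\mu^m$ is a probability measure on $E$ with finite
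$s$-energy, so $\hd E\ge s$. For each triple of balls $\gamma$ takes arbitrarily small values, so
the angles of $\prod(E\cap Q_i)$ form a set of dimension zero. These countably many sets cover
$\mathcal A(E)$. \qed

\section{Proof of Theorem \ref{dist}}

Suppose that $\hd\Delta(E)<h<1$. We must show that $2s\le h(d+1)$. Apply Lemma \ref{discr} to two
disjoint balls and $f(x,y)=|x-y|^2$. We obtain a configuration $x,y$ with $\omega$ empty and a
profile $c$ satisfying \eqref{KT}.

Choose copies $y^1,\dots,y^d\in\mathcal X_2$ of $y$ over $x$, and copies
$x^1,\dots,x^d\in\mathcal X_1$ of $x$ over $y$. All $2d+2$ points are independent. The residues
$v_i$ of the vectors $y^i-y$ form a basis of $\F^d$. Otherwise, for some $i$ and $\eps>0$, the
point $y^i$ would lie within $\delta^\eps$ of a hyperplane determined by $y,y^1,\dots,y^{i-1}$. By
Lemma \ref{discr}(a) and the hypothesis on $\mu$, its complexity given these points would be
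less than $K(y)=K(y^i)$, contradicting independence. The same holds for the vectors $x^i-x$.

Fix a small $\eta>0$. Apply Lemma \ref{difference} with $q=0$ to each of the $2d$ copies, and also
adjoin $[x]_\eta$ and $[y]_\eta$. Each adjoined object depends on only one of the independent
tuples $(x,x^1,\dots,x^d)$ and $(y,y^1,\dots,y^d)$, so the hypotheses of that lemma persist. We get
a configuration with $K(\omega)=O(\eta)$, in which $A_p(\F^d/v_i^\perp)\le c(p)$ for every $i$ and
almost every $p$.

Let $e$ be the residue of $[x]_\eta-[y]_\eta$. It is nonzero because the balls are disjoint. For
$p>0$, the difference
\[
|x-y|^2-|[x]_p-y|^2-2([x]_\eta-[y]_\eta)\cdot(x-[x]_p)
\]
has order at least $p+\min\{p,\eta\}$. Hence $A_p(\F^d/e^\perp)=0$ for almost every $p<1$.

Now apply Theorem \ref{orth} and Remark \ref{extra}. For almost every $p$ we have
$V_p^x(\sigma)\subset e^\perp$, and $V_p^x(\sigma)=0$ for $\sigma>c(p)$. The same holds for $y$. Choose a
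flag with $L_{d-1}=e^\perp$, and define $a_i,b_i$ by \eqref{coords}. Then $a_i,b_i\le c$ and $a_d=0$.
Also $b_d=0$, since $e\notin e^\perp$ by \eqref{aniso}. Theorem \ref{mann} gives
\[
\sum_i\int_0^1(a_i+b_i)\le h(d-1).
\]
On the other hand, $K([x]_1\mid\Omega^x)\ge s-h-O(\eta)$, and likewise for $y$. By \eqref{sums} and
Theorem \ref{orth}(i), the left side is at least $2(s-h)-O(\eta)$. Letting $\eta\to0$ gives
$2s\le h(d+1)$. \qed

\begin{thebibliography}{99}

\bibitem{CS} M. Cs\"ornyei and D. M. Stull, \emph{Hyperplane incidences and distance sets in
higher dimensions}, arXiv:2609.38742.

\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance
set problem in higher dimensions}, arXiv:2309.04103.

\bibitem{Er} P. Erd\H os, \emph{On sets of distances of $n$ points in Euclidean space}, Magyar
Tud. Akad. Mat. Kutat\'o Int. K\"ozl. 5 (1960).

\bibitem{Fa} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika
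32 (1985), 206--212.

\bibitem{HKK} V. Harangi, T. Keleti, G. Kiss, P. Maga, A. M\'ath\'e, P. Mattila and
B. Strenner, \emph{How large dimension guarantees a given angle?}, arXiv:1101.1426.

\bibitem{HN} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of
vector bundles on curves}, Math. Ann. 212 (1975).

\bibitem{ILL} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of
Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{IMP} A. Iosevich, M. Mourgoglou and E. A. Palsson, \emph{On angles determined by
fractal subsets of the Euclidean space via Sobolev bounds for bi-linear operators}, arXiv
preprint, 2011.

\bibitem{IP} A. Iosevich and E. A. Palsson, \emph{An improved dimensional threshold for the
angle problem}, arXiv:1807.05465.

\bibitem{LV} M. Li and P. Vit\'anyi, \emph{An introduction to Kolmogorov complexity and its
applications}, Springer.

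\bibitem{LS} N. Lutz and D. M. Stull, \emph{Bounding the dimension of points on a line},
Inform. and Comput. 275 (2020).

\bibitem{Mac} A. M. Macbeath, \emph{On measure of sumsets III. The continuous
$(\alpha+\beta)$-theorem}, Proc. Edinburgh Math. Soc. 12 (1961).

\bibitem{Mann} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of
sets of positive integers}, Ann. of Math. 43 (1942).

\bibitem{Ma} A. M\'ath\'e, \emph{Sets of large dimension not containing polynomial
configurations}, arXiv:1201.0548.

\bibitem{OA} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$
sum-product problem}, arXiv:2301.10199.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane},
arXiv:2308.08819.

\bibitem{RSV} A. Romashchenko, A. Shen and N. Vereshchagin, \emph{Combinatorial interpretation
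of Kolmogorov complexity}, Theoret. Comput. Sci. 271 (2002).

\bibitem{SW} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension
$d/2$ in $\R^d$}, Geom. Funct. Anal. 35 (2025).

\bibitem{SV} J. Solymosi and V. Vu, \emph{Distinct distances in high dimensional homogeneous
sets}, Contemp. Math. 342 (2004).

\end{thebibliography}

\end{document}
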